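\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hel}{Hel}

\title[The density threshold for stable hypersurfaces]{The threshold for density of \\ stable hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that stable hypersurfaces are not $C^2$-dense in any isotopy class of hypersurfaces of any symplectic manifold of dimension at least six. This improves both the dimension and the regularity in a theorem of Cardona and Gironella. We then show that the regularity is optimal: a closed hypersurface can be $C^1$-approximated by stable ones whenever the symplectic form restricts to a rational class on it, and without this assumption in dimension four.
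\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hamiltonian structure} on a manifold $M$ of dimension $2n+1$ is a closed two-form $\omega$ of maximal rank. It is \emph{stabilizable} if there is a one-form $\lambda$ with $\lambda\wedge\omega^n>0$ and $\ker\omega\subset\ker d\lambda$. A hypersurface of a symplectic manifold $(W,\Omega)$ is \emph{stable} if $\Omega$ restricts to a stabilizable Hamiltonian structure on it. This generalization of contact type is due to Hofer and Zehnder \cite{HZ}, and its topological study was started by Cieliebak and Volkov \cite{CV}.

This article is about the size of the set of stable hypersurfaces. It is not open in general, by Cieliebak--Frauenfelder--Paternain \cite{CFP} in dimension six and Cardona \cite{C} in dimension four. As for density, Cardona and Gironella \cite[Theorem 1]{CG} proved that if $\dim W\geq 8$, then every hypersurface is isotopic to a $C^0$-close one that is not a $C^3$-limit of stable hypersurfaces. They left open the lower dimensions, and explained why their argument does not reach the $C^2$-topology. To our knowledge theirs is the best result so far. Our first theorem settles dimension six and the $C^2$-topology.

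\begin{theorem}\label{thm:main1}
Let $M$ be an embedded hypersurface in a symplectic manifold $(W,\Omega)$ with $\dim W\geq 6$. There is an isotopy, supported in an arbitrarily small ball around any given point of $M$, that takes $M$ to a hypersurface which cannot be $C^2$-approximated by stable hypersurfaces.
\end{theorem}

The isotopy is $C^0$-small. It cannot be $C^1$-small in general, since contact type is a $C^1$-open condition. From \cite{CG} we take the idea of inserting a normally hyperbolic three-manifold with an Anosov flow, on which $d\lambda$ has to be a constant multiple of $\omega$. The submanifold used there is itself non-stable, and embedding it is what requires dimension eight. We use instead two submanifolds of contact type, which fit in $\R^4$. They force constants of opposite signs, while a suitable heteroclinic orbit forces the two constants to agree.
\medskip

One would like to replace $C^2$ by $C^1$, or even by $C^0$ as is possible for contact type hypersurfaces \cite{Ci}. Our second theorem shows that this cannot be done. Call a closed hypersurface $M$ \emph{rational} if $[\Omega|_M]$ is a real multiple of a rational class. This is invariant under isotopy, and it is automatic if $W$ is $\R^{2n+2}$, $\C P^{n+1}$ or a cotangent bundle, or if $b_2(M)\leq 1$.

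\begin{theorem}\label{thm:main2}
Let $M$ be a closed cooriented hypersurface in a symplectic manifold $(W,\Omega)$. If $M$ is rational or $\dim W=4$, then $M$ can be $C^1$-approximated by stable hypersurfaces.
\end{theorem}

\begin{cor}\label{cor:threshold}
Let $\dim W\geq 6$ and $r\in\{0,1,2,\dots,\infty\}$. In any isotopy class of closed cooriented rational hypersurfaces of $W$, the stable ones are $C^r$-dense if and only if $r\leq 1$.
\end{cor}

Theorem \ref{thm:main2} also gives an existence result in all dimensions. The three-dimensional case, for all classes, is in \cite{CV}.

\begin{cor}\label{cor:hprinciple}
On a closed oriented odd-dimensional manifold, every two-form of maximal rank is homotopic, through such forms, to a stabilizable Hamiltonian structure in any prescribed rational cohomology class.
\end{cor}

To prove Theorem \ref{thm:main2} we find a Donaldson divisor $B\subset M$ almost tangent to the characteristic foliation. Cutting a shallow groove along $B$ makes $M$ of contact type away from $B$, and the bottom of the groove is stabilized by induction on the dimension. The closest precedent is due to Massot, Niederkr\"uger and Wendl \cite{MNW}, who used the contact divisors of \cite{IMP} to deform boundaries of weak fillings into stable ones. That construction starts from a contact structure and is not an approximation result. We also rely on Donaldson's method \cite{Do} in a form due to Auroux \cite{Au1,Au2}, on the Liouville geometry of divisor complements \cite{Bi,Gx}, and on Opshtein's idea \cite{Op} of treating irrational classes with several weighted divisors.

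Two cases are not decided here: the $C^r$-topology with $r\geq2$ in dimension four, and $C^1$-density for irrational hypersurfaces when $\dim W\geq 6$.
\medskip

\textbf{Organization of this paper.} Section \ref{s:pre} fixes conventions and states the results we quote. Theorem \ref{thm:main1} is proved in Section \ref{s:T1} and Theorem \ref{thm:main2} in Section \ref{s:T2}. Neither proof uses the other.

\section{Preliminaries}\label{s:pre}

\subsection{Stable hypersurfaces and Hamiltonian structures}\label{ss:shs}

Throughout, $\dim W=2n+2$, $\omega=\Omega|_M$, and $X$ is a vector field spanning $\ker\omega$. Hamiltonian vector fields are defined by $\iota_{X_G}\Omega=-dG$. If $M$ is closed and $\alpha(X)=1$, a neighborhood of $M$ is symplectomorphic to a neighborhood of $\{t=0\}$ in
\begin{equation}\label{eq:collar}
\big(M\times\R,\ \omega+d(t\alpha)\big).
\end{equation}
The hypersurfaces $C^r$-close to $M$, for $r\geq 1$, are the graphs of $C^r$-small functions. Their characteristic vector fields are $C^{r-1}$-close to $X$.

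Let $\Lambda$ be a primitive of $\Omega$ on an open set and let $Y$ be its Liouville field, $\iota_Y\Omega=\Lambda$. Then
\begin{equation}\label{eq:liouville}
\Lambda(X_G)=Y\cdot G.
\end{equation}
So $\Lambda$ restricts to a stabilizing form on the part of $\{G=0\}$ where $Y\cdot G>0$.

The flow of $X$ acts on the symplectic bundle $Q=TM/\langle X\rangle$. If $\lambda$ stabilizes $\omega$, then $d\lambda$ descends to an invariant two-form on $Q$. Hence the endomorphism $A$ of $Q$ defined by
\begin{equation}\label{eq:A}
d\lambda(v,w)=\omega(Av,w)
\end{equation}
commutes with the flow, and it satisfies $\omega(Av,w)=\omega(v,Aw)$. The coupling functions of \cite{CG} are symmetric functions of the eigenvalues of $A$. We will need $A$ itself.

\subsection{Inputs from dynamics}\label{ss:dyn}

A closed invariant submanifold $N$ of a flow is \emph{normally hyperbolic} if there are an invariant splitting $TM|_N=TN\oplus E^-\oplus E^+$ and a number $\kappa>0$ such that the exponential rates on $TN$ are smaller than $\kappa$ in absolute value, while $E^-$ is contracted and $E^+$ is expanded at rates larger than $\kappa$.

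\begin{lemma}\label{lem:persist}
Let $N$ be a closed connected normally hyperbolic submanifold on which $X$ is a transitive Anosov field. Every $X'$ that is $C^1$-close to $X$ has an invariant $C^1$-submanifold $N'$ that is $C^1$-close to $N$ and contains every orbit staying near $N$. The flow on $N'$ is transitive.
\end{lemma}

\begin{proof}
The first claim is \cite[Theorem 4.1]{HPS}. Since $N$ is also a hyperbolic set of $X$ in the ambient manifold, structural stability \cite[\S18.2]{KH} gives an invariant set of $X'$ near $N$ on which the flow is orbit equivalent to $X|_N$. This set lies in $N'$, so it equals $N'$ by invariance of domain.
\end{proof}

Suppose now that $X$ is a characteristic field, that $N$ is as in the lemma and three-dimensional, and that $\omega|_N$ vanishes nowhere. Along a closed orbit $\gamma\subset N$ we have a splitting
\[
Q=E^{ss}\oplus E^c\oplus E^{uu},\qquad E^c=TN/\langle X\rangle,
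\]
with ranks $n-1$, $2$, $n-1$. The return map has disjoint spectra on the three summands, and it is hyperbolic on $E^c$.

For $q\in W^u(\gamma)$, let $E^u(q)\subset Q_q$ consist of the vectors that tend to zero in backward time, and $E^{uu}(q)$ of those that are $O(e^{-\kappa|t|})$. Then $E^u(q)=T_qW^u(\gamma)/\langle X\rangle$ is Lagrangian and $E^{uu}(q)$ is a hyperplane in it. The usual invariant cone argument shows that, on compact pieces of $W^u(\gamma)$, these spaces depend continuously on $q$ and on the vector field in the $C^1$-topology. In the same way we define $E^{ss}\subset E^s$ along $W^s(\gamma)$.

\subsection{Inputs from approximately holomorphic geometry}

A map or section $f$ is \emph{$\eta$-transverse} if, wherever $|f|<\eta$, its derivative has a right inverse of norm at most $1/\eta$. Let $\mathbb B\subset\mathbb B^+\subset\C^n$ be the balls of radii $1$ and $11/10$. The following is \cite[Proposition 4]{Au2} for $l\leq n$ and \cite[Proposition 2]{Au1} for $l>n$.

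\begin{theorem}[Donaldson, Auroux]\label{thm:sard}
Given $n$ and $l$, there is an integer $\nu$ with the following property. Let $0<\delta<1/4$ and $\eta=\delta\log(1/\delta)^{-\nu}$. Let $f_T\colon\mathbb B^+\to\C^l$, $T\in[-1,1]$, be a continuous family with $|f_T|\leq1$ and $\|\dbar f_T\|_{C^1}\leq\eta$. Then there is a continuous family of complex affine maps $w_T\colon\C^n\to\C^l$, with coefficients of norm at most $\delta$, such that each $f_T-w_T$ is $\eta$-transverse on $\mathbb B$.
\end{theorem}

\section{Non-density in the $C^2$-topology}\label{s:T1}

We first describe a robust obstruction to stability (Proposition \ref{prop:obstruction}) and then realize it in Euclidean space (Proposition \ref{prop:model}). In this section $n\geq2$.

\subsection{A robust obstruction}

Assume that $\Omega=d\beta$. Let $N\subset M$ be a closed invariant three-manifold on which $\omega$ vanishes nowhere. Orient $N$ by $\alpha\wedge\omega$, where $\alpha(X)>0$. Its \emph{helicity} is $\Hel(N)=\int_N\beta\wedge\omega$.

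\begin{defi}\label{def:bridge}
A \emph{bridge} in $M$ consists of two closed connected normally hyperbolic three-manifolds $N_\pm$, closed orbits $\gamma_\pm\subset N_\pm$, and a point $q\in W^u(\gamma_-)\cap W^s(\gamma_+)$, such that:
\begin{enumerate}
\item the flows on $N_\pm$ are transitive Anosov, and $\omega|_{N_\pm}$ vanishes nowhere;
\item $\Hel(N_-)$ and $\Hel(N_+)$ are non-zero and have opposite signs;
\item $E^u(q)\cap E^s(q)=0$;
\item $\omega$ pairs $E^{uu}(q)$ and $E^{ss}(q)$ non-degenerately.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:obstruction}
If $M$ contains a bridge, then no hypersurface sufficiently $C^2$-close to $M$ near the bridge is stable.
\end{prop}

\begin{proof}
The characteristic field of a $C^2$-close hypersurface is $C^1$-close to $X$. By Lemma \ref{lem:persist}, the manifolds $N_\pm$ persist as $C^1$-close $C^1$-submanifolds with transitive flows, and they contain the continuations of $\gamma_\pm$. The form $\omega$ remains nowhere zero on them, and their helicities keep their signs. By (3) the intersection of $W^u(\gamma_-)$ and $W^s(\gamma_+)$ at $q$ is transverse, so it persists. Conditions (3) and (4) persist by continuity. We keep the same names for the perturbed objects.

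Suppose that the perturbed hypersurface has a stabilizing form $\lambda$. The bridge is connected, so we may assume $\lambda(X)>0$ on it.

Both $d\lambda$ and $\omega$ restrict to invariant two-forms on the rank two bundle $TN_\pm/\langle X\rangle$. Their ratio is a continuous invariant function, hence a constant $c_\pm$ by transitivity. Stokes' theorem on the closed $C^1$-manifold $N_\pm$ gives
\[
0<\int_{N_\pm}\lambda\wedge d\beta=\int_{N_\pm}d\lambda\wedge\beta=c_\pm\Hel(N_\pm).
\]
Therefore $c_-c_+<0$.

We now show that $c_-=c_+$. The endomorphism $A$ of \eqref{eq:A} commutes with the return map of $\gamma_\pm$, so it preserves $E^c$, and it acts there as the scalar $c_\pm$. It is bounded along the orbit of $q$ and commutes with the flow. So it preserves $E^u,E^{uu},E^s,E^{ss}$, which are defined by decay rates.

On the line $E^u/E^{uu}$, the map $A$ is a scalar that is constant along the orbit of $q$. Letting time tend to $-\infty$, we see that this scalar is $c_-$. In the same way, $A$ acts on $E^s/E^{ss}$ as $c_+$.

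At the point $q$, consider $\ell=E^u\cap(E^{ss})^{\omega}$. By (4) it is a line complementary to $E^{uu}$ in $E^u$. It is preserved by $A$, because $A$ is $\omega$-symmetric. Hence $Av=c_-v$ for a generator $v$ of $\ell$. By (3), and since $E^s$ is Lagrangian, there is $w\in E^s$ with $\omega(v,w)\neq0$. As $Aw-c_+w\in E^{ss}$, we get
\[
c_-\,\omega(v,w)=\omega(Av,w)=\omega(v,Aw)=c_+\,\omega(v,w).
\]
Thus $c_-=c_+$, a contradiction.
\end{proof}

\subsection{A bridge in Euclidean space}

Write $\R^{2n+2}=\R^4\times\R^{2n-2}$, with coordinates $(z,x,y)$ and symplectic form $\omega_0+\sum_{j=1}^{n-1}dy_j\wedge dx_j$.

\begin{prop}\label{prop:model}
A compactly supported isotopy of $\R^{2n+2}$ takes the hyperplane $\{y_1=0\}$ to a hypersurface containing a bridge.
\end{prop}

\begin{proof}
\emph{Step 1: the model.} By a theorem of Givental \cite{Gi}, the closed non-orientable surface $S$ with $\chi(S)=-4$ has a Lagrangian embedding in $\R^4$. Give $S$ a metric of constant negative curvature, scaled so that its closed unit codisk bundle $D^*S$ lies in a Weinstein neighborhood. Near $N=\partial D^*S\subset\R^4$ let $K=(|p|^2-1)/2$. Then $X_K$ generates the geodesic flow on $N$, which is Anosov and transitive. (See \cite{Be} for more on Anosov hypersurfaces in four-manifolds.)

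Fix $\mu$ larger than the exponential rates of this flow, and set
\[
H=x_1K(z)+\mu(1-x_1^2)\,y_1+\mu\sum_{j\geq2}x_jy_j .
\]
Its Hamiltonian equations are
\[
\dot z=x_1X_K,\qquad \dot x_1=\mu(1-x_1^2),\qquad \dot y_1=2\mu x_1y_1-K,
\]
together with $\dot x_j=\mu x_j$ and $\dot y_j=-\mu y_j$ for $j\geq2$. As in Wilson's plug \cite{Wi}, the motion in $z$ is reversed between the two ends $x_1=\pm1$. Let
\[
Z=N\times\{|x_1|\leq1,\ x_j=0\text{ for }j\geq2,\ y=0\},\qquad N_\pm=Z\cap\{x_1=\pm1\}.
\]
On $Z$ we have $H=0$ and
\begin{equation}\label{eq:dH}
dH=x_1\,dK+\mu(1-x_1^2)\,dy_1\neq0 .
\end{equation}
So $\{H=0\}$ is a smooth hypersurface near $Z$.

Along $N_\pm$, its tangent space is $\ker dK=TN\oplus\R^{2n-2}$. The linearized flow preserves the lines spanned by $\partial_{x_1}\mp X_K/(2\mu)$, by $\partial_{y_1}$, and by $\partial_{x_j}$ and $\partial_{y_j}$ for $j\geq2$. The rates on these lines are $\mp2\mu$, $\pm2\mu$, $\mu$ and $-\mu$. Hence $N_\pm$ is normally hyperbolic. It carries the flow of $\pm X_K$ and the form $\omega_0|_N$, so condition (1) of Definition \ref{def:bridge} holds.

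The orientations of $N_+$ and $N_-$ correspond to opposite orientations of $N$. By Stokes' theorem their helicities are the two numbers $\pm\int_{D^*S}\omega_0^2$. This gives (2).

Finally, choose a closed orbit $\gamma\subset N$, and let $\gamma_\pm$ be its copies in $N_\pm$. The orbit of a point $q\in Z$ with $z\in\gamma$ and $x_1=0$ satisfies $z(t)\in\gamma$ and $x_1(t)=\tanh\mu t$. It therefore goes from $\gamma_-$ to $\gamma_+$.
\smallskip

\emph{Step 2: the isotopy.} The functions $H_s=(1-s)y_1+sH$, $s\in[0,1]$, vanish on $Z$. By \eqref{eq:dH}, their differentials vanish nowhere on $Z$. The vector field
\[
-(H-y_1)\,\nabla H_s/|\nabla H_s|^2
\]
is thus defined near $Z$ and is zero on $Z$. Cut it off away from $Z$ and let $\psi_s$ be its flow. Then $\psi_s$ fixes $Z$, and $H_s\circ\psi_s=y_1$ near $Z$. So $M_1=\psi_1(\{y_1=0\})$ coincides with $\{H=0\}$ near $Z$.
\smallskip

\emph{Step 3: general position.} Take a flow box in $M_1$ around $q$ that is disjoint from $N_\pm$ and meets the orbit of $q$ in a single segment. Choose coordinates $(\tau,w,t)$ on a neighborhood of it with $M_1=\{t=0\}$, with $\Omega=\omega_{std}+dt\wedge d\tau$, and with the segment given by $w=0$. Replace $M_1$ by the graph
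\[
t=\chi_1(\tau)\chi_2(w)P(w).
\]
Here $P$ is a small quadratic form, $\chi_1$ is a bump function of integral one, and $\chi_2$ is a cut-off function equal to $1$ near $0$.

The segment remains an orbit, and the linearized holonomy across the box becomes the time-one map of $\pm P$. We obtain in this way every $g\in\mathrm{Sp}(2n,\R)$ near the identity. The flag $E^{uu}\subset E^u$ at the entrance of the box and the flag $E^{ss}\subset E^s$ at its exit do not change.

Conditions (3) and (4) now say that two polynomials in $g$ do not vanish. Neither is identically zero on the connected group $\mathrm{Sp}(2n,\R)$, because this group acts transitively on pairs formed by a Lagrangian subspace and a hyperplane in it. So (3) and (4) hold for some arbitrarily small $P$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}
Near the given point, choose Darboux coordinates in which $M=\{y_1=0\}$. Dilations multiply the symplectic form by a constant, so they take bridges to bridges. Conjugating the isotopy of Proposition \ref{prop:model} by a dilation, we can place its support and the bridge in an arbitrarily small ball of the chart. Proposition \ref{prop:obstruction} applies to the resulting hypersurface. \qed

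\section{Density in the $C^1$-topology}\label{s:T2}

We construct the divisor in Section \ref{ss:sections} and the groove in Section \ref{ss:groove}. After a normal form in Section \ref{ss:normal}, the groove is smoothed and stabilized in Section \ref{ss:proof2}.

Let $M$ be closed, with $n\geq1$. We work in the model \eqref{eq:collar}. Put $\xi=\ker\alpha$, choose an $\omega$-compatible complex structure $J$ on $\xi$, and use the metric $dt^2+\alpha^2+g_\xi$, where $g_\xi=\omega(\cdot,J\cdot)$. For a section $s$ of a Hermitian bundle with connection, $\nabla_\xi s=\partial s+\dbar s$ denotes the restriction of $\nabla s$ to $\xi$.

There are two parameters: a small $\eps>0$, and an integer $k$ that is large in terms of $\eps$. In particular $k^{-1/4}\leq\eps^2$. Constants in $O(\cdot)$ depend on neither.

\subsection{Sections that vary slowly along the characteristics}\label{ss:sections}

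Odd-dimensional versions of Donaldson's theorem appear in \cite{IMP,Mo}. We need in addition that the derivative along $X$ be small compared with the transversality constant. We obtain this by running Donaldson's globalization argument \cite[\S3]{Do} with a longer scale in the direction of $X$.

\begin{prop}\label{prop:sections}
Fix $m$. For each $k$, let $L_1,\dots,L_m$ be Hermitian line bundles on $M$ with unitary connections of curvature $-i\sigma_j$, where $\sigma_j-k\omega$ is bounded in $C^\infty$ independently of $k$. There is $\eta>0$ such that, for all small $\eps$ and all large $k$, there are sections $s_j$ of $L_j$ satisfying:
\begin{enumerate}
\item[(a)] $|\nabla_\xi s_j|=O(\sqrt k)$;
\item[(b)] $|\dbar s_j|\leq\eps^2\sqrt k$ and $|\nabla_Xs_j|\leq\eps^2\sqrt k$;
\item[(c)] $|\partial s_j|\geq\eta\sqrt k$ wherever $|s_j|\leq\eta$;
\item[(d)] if $n=1$, the sets $\{|s_j|\leq\eta\}$ are pairwise disjoint.
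\end{enumerate}
\end{prop}

\begin{proof}
Until the last paragraph, norms and distances refer to $g_k=k^{1/2}\alpha^2+k\,g_\xi$, and transversality refers to the derivative along $\xi$. We will fix a number $\Delta$, then a radius $R$, and finally take $k$ large. The constants $C,c>0$ are independent of all three.
\smallskip

\emph{Step 1: local sections.} Around each $p\in M$ choose coordinates $(\tau,z)\in\R\times\C^n$, with uniform size and bounds, in which $X=\partial_\tau$, the form $\omega$ is standard, and $J_p$ projects to $i$. Rescale them by $T=k^{1/4}\tau$ and $Z=k^{1/2}z$. Then $k^{1/4}\alpha=dT+O(k^{-1/4})$ on any fixed ball.

It follows that on any fixed ball, as $k\to\infty$, the following hold in $C^\infty$ and uniformly in $p$. The metric $g_k$ tends to the Euclidean one, $(\xi,J)$ tends to $(\ker dT,i)$, and $\sigma_j$ tends to the standard form in $Z$. In the radial trivialization, the connection tends to $d+\frac14\sum(Z_a\,d\bar Z_a-\bar Z_a\,dZ_a)$, for which $e^{-|Z|^2/4}$ is holomorphic.

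Let $\chi_0$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
e_p=\chi_0(|T|)\,\chi_0(|Z|/R)\,e^{-|Z|^2/4}.
\]
We will add up sections $v=w(T,Z)e_p$, where $w$ is complex affine in $Z$ with coefficients bounded by some $\delta\leq1$. The function $w$ will be taken from a finite list of smooth functions that depends on neither $k$ nor $p$. For $k$ large, such a section is supported within distance $3R$ of $p$, and at distance $d$ from $p$ it satisfies
\begin{equation}\label{eq:peak}
|v|+|\nabla_\xi v|\leq C\delta e^{-d^2/8},\qquad |\dbar v|+|\nabla_\xi\dbar v|\leq Ce^{-R^2/16}e^{-d^2/8}.
\end{equation}
Indeed, these bounds hold in the flat model, where no $T$-derivative occurs and $\dbar v$ is supported in $\{|Z|\geq R\}$. The error terms tend to zero with $k$.

Let $\mathcal P$ be a maximal $\frac12$-separated subset of $M$. The boxes $Q_p=\{|T|\leq1,\ |Z|\leq1\}$, $p\in\mathcal P$, cover $M$. If $s$ is a sum of sections as above, with a bounded number of terms for each $p\in\mathcal P$, then \eqref{eq:peak} gives
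\begin{equation}\label{eq:sum}
|s|+|\nabla_\xi s|\leq C,\qquad|\dbar s|+|\nabla_\xi\dbar s|\leq Ce^{-R^2/16}.
\end{equation}
Moreover, the full $C^3$-norm of $s$ is bounded independently of $k$.
\smallskip

\emph{Step 2: transversality in one box.} Let $s$ be such a sum, in a direct sum of $l$ of the bundles. Consider $f=s/e_p$ on $[-1,1]\times\mathbb B^+$. Given $\delta$, the estimates \eqref{eq:sum} allow us to apply Theorem \ref{thm:sard} to $f/C$, once $R$ and then $k$ are large. We obtain $w$, with coefficients bounded by $\delta$, such that $s-we_p$ is $c\,\delta\log(1/\delta)^{-\nu}$-transverse on $Q_p$.

We must check that $w$ can be taken from a finite list. As $k$ and $p$ vary, the functions $f$ are bounded in $C^2$, so they form a precompact set in $C^1$. Transversality is stable under $C^1$-small changes. Hence, after halving $c$, finitely many families $w$ serve for all $f$, and we may take them smooth in $T\in\R$.
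\smallskip

\emph{Step 3: globalization.} Split $\mathcal P$ into $\Delta$-separated classes $\mathcal P_1,\dots,\mathcal P_I$, with $I\leq C\Delta^{2n+1}$. Suppose that $s$ is $\eta_{i-1}$-transverse on the boxes of the first $i-1$ classes. Apply Step 2 with $\delta_i=\eta_{i-1}/C$ at all the points of $\mathcal P_i$ simultaneously.

By \eqref{eq:peak}, the earlier boxes remain $\eta_{i-1}/2$-transverse. On a box $Q_p$ with $p\in\mathcal P_i$, the other points of $\mathcal P_i$ contribute at most $C\delta_ie^{-\Delta^2/16}$. So the new section is $\eta_i$-transverse on the boxes of the first $i$ classes, with $\eta_i=c\,\delta_i\log(1/\delta_i)^{-\nu}$, provided that
\begin{equation}\label{eq:sep}
Ce^{-\Delta^2/16}\leq\log(1/\delta_i)^{-\nu}.
\end{equation}
For any fixed small $\delta_1$, the recursion gives $\log(1/\delta_i)=O(i^2)$. For $i\leq I$ this is polynomial in $\Delta$, so \eqref{eq:sep} holds at all steps when $\Delta$ is large. We end with an $\eta_I$-transverse section, which differs from the initial one by at most $C\delta_1$ together with its derivative along $\xi$. The number $\eta_I$ depends on neither $R$ nor $k$.

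Run this procedure once for each $L_j$, starting from the zero section. If $n=1$, run it again for each $L_j\oplus L_{j'}$ with $j\neq j'$, taking $\delta_1$ small enough to retain the earlier estimates. In this case $\xi$ has real rank two, so transversality is a lower bound on $|(s_j,s_{j'})|$. This gives (d).
\smallskip

Finally, take $R$ so large that also $Ce^{-R^2/16}\leq\eps^2$, and return to the original metric. We get (a), (c) and the first half of (b). The second half holds for $k$ large, because $k^{-1/4}|\nabla_Xs_j|$ is bounded independently of $k$.
\end{proof}

\subsection{A groove of contact type}\label{ss:groove}

From now on, $M$ is as in Theorem \ref{thm:main2}. We write
\[
k\omega=\sum_jc_j\sigma_j,\qquad c_j\geq0,\qquad\sum_jc_j=1,
\]
where the $[\sigma_j]/2\pi$ are integral and the $\sigma_j-k\omega$ are bounded in $C^\infty$. If $M$ is rational, we rescale $\Omega$ so that $[\omega]/2\pi$ is integral, and take $m=1$ and $\sigma_1=k\omega$.

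If $M$ is not rational, then $n=1$. Fix closed forms $\zeta_a$ whose classes, divided by $2\pi$, are a basis of the integral lattice in $H^2(M;\R)$. Write $k[\omega]=\sum x_a[\zeta_a]$. We take the forms $k\omega+\sum(v_a-x_a)\zeta_a$, where $v$ runs over the vertices of a unit lattice cube containing $x$. The $c_j$ express $x$ as a convex combination of these vertices.

Apply Proposition \ref{prop:sections}, and discard the indices with $c_j=0$. In both cases the sets $\{|s_j|\leq\eta\}$ are pairwise disjoint. Pull the bundles and sections back to $M\times\R$, and put
\[
B=\bigcup_js_j^{-1}(0)\subset M,\qquad D=B\times(-2\eps^2,2\eps^2).
\]

\begin{lemma}\label{lem:divisor}
The submanifold $D$ is symplectic. Along $s_j^{-1}(0)$, its symplectic normal plane is $O(\eps^2)$-close to the complex line $(\ker\partial s_j)^\perp\subset\xi$, and $\nabla s_j$ maps this plane to $L_j$ preserving orientation.
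\end{lemma}

\begin{proof}
By (b) and (c), $TD=\ker\nabla s_j$ is $O(\eps^2)$-close to $\ker\partial s_j\oplus\langle X,\partial_t\rangle$. On the other hand, $\Omega$ is $O(\eps^2)$-close to $\omega+dt\wedge\alpha$ along $D$. All claims follow.
\end{proof}

The real one-form $\beta_j=-\im(\nabla s_j/s_j)$ satisfies $d\beta_j=\sigma_j$. Hence
\[
\Lambda=t\alpha+\frac1k\sum_jc_j\beta_j
\]
is a primitive of $\Omega$ over $M\setminus B$. Let $Y$ be its Liouville field.

Choose $\chi\colon[0,\infty)\to\R$ smooth, with $\chi(x)=x$ for $x\leq\eta/2$, with $\chi$ constant on $[\eta,\infty)$, and with $0\leq\chi'\leq1$. The groove is the graph of
\[
h=k^{-1/4}+\eps k^{-1/2}\sum_j\chi(|s_j|).
\]
This function is Lipschitz, it is smooth off $B$, and $|h|+|dh|=O(\eps)$. It takes a constant value $t_0\in(0,2\eps^2)$ on $B$. By (b) and (c),
\begin{equation}\label{eq:slope}
h-t_0\geq\tfrac12\eps\eta\,\dist(\cdot,B)\quad\text{near }B.
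\end{equation}

\begin{prop}\label{prop:groove}
On the graph of $h$ over $M\setminus B$, the function $Y\cdot(t-h)$ is positive, and it tends to $+\infty$ at $B$.
\end{prop}

\begin{proof}
The Hamiltonian field of $t-h$ projects to $X+V$, where $V\in\xi$ solves
\[
\iota_V(\omega+h\,d\alpha)|_\xi=(dh-h\,\iota_Xd\alpha)|_\xi .
\]
Thus $V=V_0+O(k^{-1/4})$, where $V_0\in\xi$ is defined by $\iota_{V_0}\omega|_\xi=dh|_\xi$. In particular $V_0=O(\eps)$. By \eqref{eq:liouville},
\begin{equation}\label{eq:Yh}
Y\cdot(t-h)=h+\frac1k\sum_jc_j\,\beta_j(X+V).
\end{equation}
The terms with $|s_j|\geq\eta/2$ contribute $O(k^{-1/2})$, which is dominated by $h\geq k^{-1/4}$.

At a given point there is at most one other term. For that term $0<|s_j|<\eta/2$, and we write $(|s_j|/s_j)\nabla s_j=\phi+i\psi$ with $\phi,\psi$ real one-forms. Then
\[
\phi=d|s_j|,\qquad\beta_j=-\psi/|s_j|,\qquad dh=\eps k^{-1/2}\phi .
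\]
The last equation says that $JV_0$ is $\eps k^{-1/2}$ times the $g_\xi$-dual of $\phi|_\xi$. By (b) and (c) we have
\[
|\psi(X)|\leq\eps^2\sqrt k,\qquad\psi|_\xi=-\phi\circ J+O(\eps^2\sqrt k),\qquad\big|\phi|_\xi\big|\geq(\eta-\eps^2)\sqrt k .
\]
Therefore, for $\eps$ small,
\[
-\psi(X+V)=\eps k^{-1/2}\big|\phi|_\xi\big|^2+O(\eps^2\sqrt k)\geq\tfrac12\eps\eta^2\sqrt k .
\]
So this term of \eqref{eq:Yh} is at least $c_j\eps\eta^2/(2\sqrt k\,|s_j|)$. Both claims follow.
\end{proof}

\subsection{Normal form along the divisor}\label{ss:normal}

We now fix $\eps$ and $k$. Constants in this subsection may depend on them. The graph of $h$ meets $D$ exactly in $B_0=B\times\{t_0\}$, and we only need to understand $\Lambda$ near $B_0$. The components of $B_0$ are treated separately. Near one contained in $s_j^{-1}(0)$, write $s=s_j$ and $c=c_j/k>0$.

The form $\Lambda-c\beta_j$ is smooth across $D$. Absorbing it into the connection of $L_j$, we may assume that $\Lambda=-c\im(\nabla s/s)$ and that $\nabla$ has curvature $-i\Omega/c$. This does not change $\nabla s$ along $D$.

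Let $\pi\colon E=L_j|_D\to D$ be the restricted bundle, $r$ its fiberwise norm, and $\rho=r^2/2$. Let $e$ be the tautological section of $\pi^*E$ and $\theta=\im(\nabla e/e)$ the connection form, so that $d\theta=-\pi^*\Omega|_D/c$. Put
\[
\Lambda_0=(\rho-c)\,\theta,\qquad\Omega_0=d\Lambda_0=d\rho\wedge\theta+(1-\rho/c)\,\pi^*\Omega|_D .
\]
The form $\Omega_0$ extends over the zero section and is symplectic on $\{\rho<c\}$. The Liouville field of $\Lambda_0$ is $(\rho-c)\partial_\rho$. This is the standard model near a divisor, compare \cite{Bi,Gx}.

\begin{lemma}\label{lem:normal}
A neighborhood of $B_0$ in $W$ is symplectomorphic, by a map fixing $D$, to a neighborhood of $B_0$ in $(E,\Omega_0)$. Moreover, $\Lambda$ can be changed by an exact form supported there to a primitive $\Lambda'$ that equals $\Lambda_0$ near $B_0$, and whose Liouville field $Y'$ satisfies $Y'\cdot(t-h)>0$ on the graph of $h$ over $M\setminus B$.
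\end{lemma}

\begin{proof}
By Lemma \ref{lem:divisor}, a positive multiple of $\nabla s$ is a symplectic isomorphism from the symplectic normal bundle of $D$ to $E$. The symplectic neighborhood theorem gives an identification inducing this isomorphism.

Identify $L_j$ with $\pi^*E$ by radial parallel transport. The connection of $L_j$ then equals $\pi^*\nabla-(i/c)\rho\theta$. Indeed, their difference is a closed one-form that vanishes on the zero section and on radial vectors.

By our choice of identification, $s=\mu e+O(r^2)$ for a positive function $\mu$ on $D$. Hence $F=-c\arg(s/e)$ is well defined off $D$, with $F=O(r)$ and $dF=O(1)$, and we have $\Lambda=\Lambda_0+dF$. Put
\[
\Lambda'=\Lambda-d\big(\chi_0(r/r_1)F\big).
\]
Then $\Lambda'=\Lambda_0$ for $r\leq r_1$. The difference $Y'-Y$ is supported in $\{r\leq2r_1\}$ and is bounded independently of $r_1$. Since $dh$ is bounded and $Y\cdot(t-h)\to+\infty$ at $B$, the inequality of Proposition \ref{prop:groove} survives for $r_1$ small.
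\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{ss:proof2}

We argue by induction on $n$. For $n=0$, the hypersurface is a union of circles and is stable. Let $n\geq1$, and carry out the constructions above. The hypersurfaces $B\times\{t\}$ of the symplectic manifold $D$ are closed and cooriented, and they are either rational or one-dimensional. So the inductive hypothesis applies to them. We will produce a smooth function $h'$ with $\|h'\|_{C^1}=O(\eps)$ whose graph is stable.
\smallskip

\emph{Step 1: a symmetric bottom for the groove.} Along $B_0$, the hypersurface $\pi^{-1}(B_0)$ is tangent to the sum of $TB$ and the symplectic normal plane of $D$. By Lemma \ref{lem:divisor}, it is therefore, near $B_0$, the graph of a function $h_0$ with $h_0|_B=t_0$ and $|dh_0|=O(\eps^2)$. For $\eps$ small, \eqref{eq:slope} gives a compact neighborhood $U$ of $B$ in $M$ such that $h_0<h$ on $\partial U$. We take $U$ so small that the graph of $h_0|_U$ lies in the open set where $\Lambda'=\Lambda_0$.

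Choose $t_1>t_0$ close to $t_0$. By induction, there is a stable hypersurface $B'\subset D\cap\{t>t_0\}$ that is as $C^1$-close to $B\times\{t_1\}$ as we like. Let $\lambda_B$ be a stabilizing form on $B'$. Take a collar of $B'$ in $D$, with transverse coordinate $u$, on which
\[
\Omega|_D=\Omega|_{B'}+d(u\lambda_B).
\]
Changing the signs of $u$ and $\lambda_B$ if necessary, we assume that $u$ increases with $t$ along $B'$. For $\delta>0$ consider
\[
\Sigma=\{G=0\},\qquad G=u\circ\pi-\delta\rho .
\]
As $\delta\to0$, this converges smoothly to $\pi^{-1}(B')$. So if $B'$ is close to $B_0$ and $\delta$ is then small, $\Sigma$ is over $U$ the graph of a function $h_1$ that is $C^1$-close to $h_0$. In particular, $|dh_1|=O(\eps^2)$ and $h_1<h$ on $\partial U$. We also have $h_1>h$ on $B$, because $\Sigma\cap D=B'$ lies above $B_0$. Finally,
\[
Y'\cdot G=\delta(c-\rho)>0,
\]
so $Y'\cdot(t-h_1)>0$ on the graph of $h_1$ over $U\setminus B$.
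\smallskip

\emph{Step 2: gluing.} Let $h'$ be equal to $h$ outside $U$, and to a regularized maximum of $h$ and $h_1$ on $U$. It equals $h_1$ near $B$ and $h$ near $\partial U$, so it is smooth. At each point, $dh'$ is a convex combination of $dh$ and $dh_1$. Thus $\|h'\|_{C^1}=O(\eps)$.

The regularization takes place in an arbitrarily small neighborhood of the intersection of the two graphs. This intersection is compact and disjoint from $D$, and both $Y'\cdot(t-h)$ and $Y'\cdot(t-h_1)$ are positive on it. Hence $Y'\cdot(t-h')>0$ on $M'\setminus B'$, where $M'$ is the graph of $h'$. By \eqref{eq:liouville}, the form $\Lambda'$ stabilizes $M'\setminus B'$.
\smallskip

\emph{Step 3: extension over $B'$.} For some $\rho_0>0$, the part $\{\rho\leq\rho_0\}$ of $M'$ near $B'$ coincides with that of $\Sigma$. There we interpolate between two one-forms, as is done in the integrable regions of \cite{CV}.

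Let $R_B$ be the Reeb field of $\lambda_B$, extended to the collar independently of $u$. It is the Hamiltonian field of $u$ in $D$. If $\widetilde R_B$ denotes its horizontal lift, then the characteristic field of $\Sigma$ is
\[
X_G=\frac{c}{c-\rho}\,\widetilde R_B-\delta\,\partial_\theta .
\]
Let $\widehat\lambda$ be the pullback of $\lambda_B$ by $\pi$ and the projection of the collar. On $\Sigma$, the field $X_G$ lies in the kernels of $d\rho$, $d\Lambda_0$ and $d\widehat\lambda$. Moreover,
\[
\Lambda_0(X_G)=\delta(c-\rho),\qquad\widehat\lambda(X_G)=\frac{c}{c-\rho}.
\]
Choose a non-decreasing function $a(\rho)$ equal to $0$ near $0$ and to $1$ near $\rho_0$, and set
\[
b(\rho)=\frac{\delta}{c}\int_\rho^{\rho_0}a'(x)(c-x)^2\,dx,\qquad\lambda=a(\rho)\,\Lambda_0+b(\rho)\,\widehat\lambda .
\]
The form $\lambda$ is smooth along $B'$, and it agrees with $\Lambda'$ near $\rho=\rho_0$. On $\Sigma$ we have
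\[
\iota_{X_G}d\lambda=-\Big(a'\,\delta(c-\rho)+b'\,\frac{c}{c-\rho}\Big)\,d\rho=0 .
\]
Also $\lambda(X_G)>0$, since $a,b\geq0$ and $b>0$ wherever $a<1$. Extended by $\Lambda'$, the form $\lambda$ stabilizes all of $M'$. As $\eps$ is arbitrarily small, this completes the induction. \qed
\medskip

Corollary \ref{cor:threshold} follows by combining Theorems \ref{thm:main1} and \ref{thm:main2}.

\begin{proof}[Proof of Corollary \ref{cor:hprinciple}]
By McDuff's $h$-principle \cite{McD}, a two-form of maximal rank is homotopic, through such forms, to a Hamiltonian structure $\omega$ in any prescribed class. Theorem \ref{thm:main2}, applied in \eqref{eq:collar}, gives a $C^1$-small function $h$ such that $\omega+d(h\alpha)$ is stabilizable. This form is cohomologous to $\omega$, and the segment joining the two consists of Hamiltonian structures.
\end{proof}

\begin{Remark}
Rationality is used only to make the divisor smooth. For an irrational class with $n\geq2$, the zero sets of the $s_j$ intersect, and the normal form and the induction would have to be carried out along their crossings. We have not done this.
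\end{Remark}

\end{document}
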